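\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cb}{cb}
\def\arr{\rightarrow}

\title[The growth of Krull dimension over free groups]
{Closed subgroups and the growth of Krull dimension over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-abelian free group of finite rank and let $F_n$ be
free of rank $n$. A normal subgroup $U$ of $F_n$ is $F$-closed if
$F_n/U$ is residually $F$, and prime if $F_n/U$ is fully residually
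$F$, that is, a limit group. The greatest length of a chain of primes
is the Krull dimension $\kappa(n)$. If constants are allowed, one
obtains the dimension of the affine space $F^n$. Louder proved that
these numbers are finite. We show that they grow at least
exponentially, and we bound them explicitly from above:
$3\cdot 2^{n-2}\le\kappa(n)\le (4n)^{3(n+1)(n+2)}$ and
$2^{n+1}-2\le\dim F^n\le n^{O(n^2)}$. For chains of iterated
centralizer extensions, $2^{n+1}-2$ is the exact maximum. In contrast,
the Cantor--Bendixson rank of $F_n$ among limit groups is exactly
$2n-4$.
\end{abstract}

\maketitle

Plotkin \cite{P} and Baumslag, Myasnikov and Remeslennikov \cite{BMR}
developed an algebraic geometry over an arbitrary group $G$. Its
radical ideals are the {\it $G$-closed} subgroups of the free groups
$F_n$, the intersections of kernels of homomorphisms $F_n\arr G$.
G\"obel and Shelah \cite{GS} showed that the quasiidentities of $G$
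need not determine this geometry. They do determine it when $G=F$ is
free of finite rank $r\ge 2$, see \cite{MR}. We ask for the dimension
of the geometry in this case.

A family of homomorphisms {\it discriminates} a group if every finite
subset of the group is mapped injectively by some member of the family.
A {\it limit group} is a finitely generated group, possibly trivial,
which is discriminated by its homomorphisms to $F$. A normal subgroup
of $F_n$ is {\it prime} if the quotient is a limit group. Every
$F$-closed subgroup is a finite intersection of primes \cite{BMR,S}.
By a {\it chain} we mean a finite sequence of limit groups joined by
non-injective epimorphisms.

\begin{definition}
The Krull dimension $\kappa(n)$ is the supremum of the lengths $k$ of
chains $F_n=L_0\arr\dots\arr L_k$. The dimension $\dim F^n$ is the
supremum of the lengths of chains $F*F_n=L_0\arr\dots\arr L_k$ in which
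$F$ embeds in each $L_j$ and each $L_j$ is discriminated by its
retractions onto $F$.
\end{definition}

By \cite{BMR}, $\dim F^n$ is the dimension of $F^n$ in its Zariski
topology. Clearly $\dim F^n\le\kappa(n+r)$. There is also a topological
measure of size. The normal subgroups of a limit group $L$ with limit
group quotient form a subspace of $\{0,1\}^L$, and we write $\cb(L)$
for the Cantor--Bendixson rank of the trivial subgroup in this space.
Since $L$ is finitely presented, this is its rank in the space of
marked limit groups \cite{CG}, for any marking. The following is known.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] {\rm (Louder \cite{L1})} $\kappa(n)$ is finite for every $n$.
\item[(b)] {\rm (Ould Houcine \cite{OH})} $\cb(L)$ is finite for every
limit group $L$.
\item[(c)] {\rm (see \cite{CR})} $\dim F^1=2$.
\end{enumerate}
\end{theorem}

Part (a) answered a question of Sela, and it is stated without a
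formula for the bound. For the special chains called strict
resolutions, Louder \cite{L2} obtained the bound $3n$. Together with
(c) and with classical geometry, this suggests that dimension should
grow slowly with $n$. We show that it grows at least exponentially:
one more variable is enough to double the length of a chain. We also
give an explicit upper bound, whose proof does not use
Theorem~\ref{known}.

Write $b(G)=\dim H_1(G;\Q)$. An {\it iterated extension} is a group
$E=E_h$, where the {\it base} $E_0$ is free of finite rank and
$$E_{l+1}=E_l*_{C_l}(C_l\times\Z^{m_l})\qquad(0\le l<h),$$
each $C_l$ being the centralizer of a non-trivial element of $E_l$ and
infinite cyclic. We use the following standard facts, see
\cite{Ba,CG,KM,S}.

\begin{enumerate}
\item[(L1)] Limit groups are finitely presented and locally indicable.
Their abelian subgroups are free abelian of finite rank, and the
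centralizers of their non-trivial elements are abelian and malnormal.
A non-cyclic limit group $L$ has $b(L)\ge2$.
\item[(L2)] $E_{l+1}$ is discriminated by its retractions onto $E_l$,
so iterated extensions are limit groups. Every limit group embeds in an
iterated extension.
\item[(L3)] Every non-cyclic abelian subgroup of $E$ is conjugate into
some $C_l\times\Z^{m_l}$, and the projection of this group onto
$\Z^{m_l}$ extends to $E$. Hence, for an abelian subgroup $Z$ of a
limit group $L$, the kernel of $Z\arr H_1(L;\Q)$ is cyclic.
\end{enumerate}

The embedding theorem in (L2), due to Kharlampovich and Myasnikov, is
usually stated with arbitrary centralizers. By (L3), extending a
non-cyclic centralizer only increases an earlier $m_l$. We say that $E$
is an iterated extension {\it over $F$} if $F$ is a free factor of
$E_0$. Such a group is discriminated by its retractions onto $F$.

Here is the doubling construction. Let $L$ be a non-abelian iterated
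extension and let $L\arr L'$ be an epimorphism onto a limit group, with
kernel $K\ne1$. Some term $\gamma_i(L)$ of the lower central series
meets all the groups $C_l\times\Z^{m_l}$ trivially. Indeed, these
groups meet $\gamma_2(L)$ inside $C_l$, and each $C_l$ survives in a
free quotient, hence in a torsion-free nilpotent one. By (L1) the
normal subgroup $K$ is not abelian and therefore not nilpotent. So we
can choose $1\ne w\in K\cap\gamma_i(L)$. The centralizer $C$ of $w$ is
cyclic by (L3), and $C\le K$ because $L'$ is torsion-free. We obtain
two epimorphisms
\begin{equation}\label{double}
L*\langle t\rangle\ \arr\ L*_C(C\times\langle t\rangle)\ \arr\
L'*\langle t\rangle .
\end{equation}
The first kills $[w,t]$ and the second kills $w$. Afterwards $t$ is a
free letter again, and it can be used in the same way at the next step
of a chain.

\begin{theorem}\label{main}
For all $n\ge2$,
$$3\cdot2^{n-2}\ \le\ \kappa(n)\ \le\ (4n)^{3(n+1)(n+2)}$$
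and
$$2^{n+1}-2\ \le\ \dim F^n\ \le\ \kappa(n+r).$$
\end{theorem}

The construction is optimal in the class of groups that it uses.

\begin{theorem}\label{exact}
The greatest length of a chain of iterated extensions over $F$ which
starts with $F*F_n$, and whose maps are the identity on $F$, is exactly
$2^{n+1}-2$.
\end{theorem}

We do not know whether $\dim F^n=2^{n+1}-2$. For arbitrary limit groups
the gap in Theorem~\ref{main} remains open. The topological rank behaves
quite differently. Let $b_1^{(2)}$ denote the first $\ell^2$-Betti
number.

\begin{theorem}\label{CB}
If $L$ is a non-abelian limit group, then
$\cb(L)\le b(L)+b_1^{(2)}(L)-3$. Moreover $\cb(F_n)=2n-4$ for all
$n\ge2$.
\end{theorem}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{main}
and~\ref{exact}]
If $L$ is an iterated extension with base $E_0$, then
$L*\langle t\rangle$ is one with base $E_0*\langle t\rangle$. Suppose
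we have a chain of length $k$ from $F*F_n$ to $F$, consisting of
iterated extensions over $F$. Applying \eqref{double} at each step
gives a chain of length $2k$ from $F*F_{n+1}$ to $F*\langle t\rangle$.
We append
$$F*\langle t\rangle\arr F*_C(C\times\langle t\rangle)\arr F,$$
where $C$ is a maximal cyclic subgroup of $F$. The new length is
$2k+2$. Starting with $k=0$ for $n=0$ we reach $2^{n+1}-2$.

Without constants, start with $F_2\arr\Z^2\arr\Z\arr1$. Suppose a chain
of iterated extensions of length $k$ starts with $F_n$ and ends in this
way. Applying \eqref{double} to its first $k-2$ steps leads from
$F_{n+1}$ to $\Z^2*\Z$. We append
$\Z^2*\Z\arr F_2\arr\Z^2\arr\Z\arr1$ and get length $2k$.
\end{proof}

For the upper bound we split the first group of a chain and compare
each later group with the graph of groups formed by the images of the
vertex groups. This comparison is in the spirit of \cite{L1}. The new
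point is that any difference between the two is detected by a drop of
$b_1^{(2)}$, and that these drops can be counted by a weighted sum.

Let $N$ be a countable locally indicable group. By
\cite[Theorem~1.1]{JL}, the division closure $\D(N)$ of $\CC[N]$ in the
algebra of operators affiliated to the von Neumann algebra of $N$ is a
division ring, namely the Hughes-free one. If $H\le N$, then
$\D(H)\subseteq\D(N)$. We need two properties.

\begin{enumerate}
\item[(D1)] If $g_1H,\dots,g_mH$ are distinct cosets and
$\sum g_iu_i=0$ with $u_i\in\D(H)$, then all $u_i$ are zero.
\item[(D2)] Let $L$ be a limit group and $\CC[L]\arr\Delta$ a
homomorphism to a division ring. The rank over $\Delta$ of a matrix over
$\CC[L]$ is at most its rank over $\D(L)$.
\end{enumerate}

For (D1), write $u_i=a_is^{-1}$ with $a_i$ and $s$ in the von Neumann
algebra of $H$, see \cite[Chapter~8]{Lu}. Then $\sum g_ia_i=0$ in
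$\ell^2(N)$, and the summands have disjoint supports. Property (D2) is
proved by Jaikin-Zapirain \cite{J} for all groups which are residually
(locally indicable and amenable). Limit groups are residually
torsion-free nilpotent, so it applies.

Let $G$ be finitely generated, with a homomorphism $G\arr N$. The
cocycles $\delta:G\arr\D(N)$, where $\delta(gh)=\delta(g)+g\delta(h)$,
form a right vector space over $\D(N)$. Let $z(G)$ be its dimension.
This space is the solution space of the Fox Jacobian of a presentation
of $G$, so $z(G)$ does not change when $N$ is replaced by the image of
$G$. For the identity map of a finitely generated $N$ we denote the
dimension by $d(N)$. Thus $d(1)=0$, while $d(N)=1+b_1^{(2)}(N)$ for
$N\ne1$. Also $d(N)$ is at most the number of generators of $N$.
Applying (D2) to the augmentation gives $d(L)\le b(L)$ for limit
groups.

A cocycle defines an affine action $g\cdot u=gu+\delta(g)$ on $\D(N)$.
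If $c$ has non-trivial image in $N$, then $c$ has the unique fixed
point $(1-c)^{-1}\delta(c)$, and every element commuting with $c$ fixes
it too. So an abelian group with non-trivial image has $H^0=H^1=0$ and
$z=1$. The Mayer--Vietoris sequence now gives the next lemma.

\begin{lemma}\label{MV}
Let $G$ be the fundamental group of a finite graph of finitely
generated groups $G_v$, whose edge groups are abelian with non-trivial
images in $N$. Then restriction
$$H^1(G;\D(N))\arr\bigoplus_vH^1(G_v;\D(N))$$
is an isomorphism. Hence $z(G)-1=\sum_v(z(G_v)-1)$, and every cocycle
on a vertex group extends to $G$.
\end{lemma}

For a free product we have $z(A*B)=z(A)+z(B)$, and again cocycles on
the factors extend. Part (b) of the following lemma is related to
results of Peterson and Thom \cite{PT}.

\begin{lemma}\label{sep}
\begin{enumerate}
\item[(a)] Let $E$ be an iterated extension and $\pi:E\arr E_0$ a
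retraction which kills no $C_l$. Suppose the Fox gradients of
$\pi(g_1),\dots,\pi(g_m)$ are left linearly independent over $\D(E_0)$.
Then a cocycle $E\arr\D(E)$ can take arbitrary values on
$g_1,\dots,g_m$.
\item[(b)] If $c,c'$ are non-commuting elements of a limit group $P$,
there is a cocycle $\delta:P\arr\D(P)$ with $\delta(c)=0\ne\delta(c')$.
In particular $d(P)\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $J$ be the Jacobian of a finite presentation of $E$, and let
$J'$ be $J$ with the gradients of $g_1,\dots,g_m$ added as rows. By
Lemma~\ref{MV}, applied $h$ times, the cocycles of $E$ form a space of
dimension $\rk E_0$ both over $\D(E)$ and over $\D(E_0)$. So $J$ has
the same rank over both rings. Over $\D(E_0)$ we have
$\rk J'=\rk J+m$, since cocycles of $E_0$ pull back to $E$. By (D2) the
same holds over $\D(E)$.

(b) First let $P$ be free. View the gradient $\partial g$ as the path
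from $1$ to $g$ in the Cayley tree. We claim that $\partial c$ and
$\partial c'$ are independent over the Mal'cev--Neumann series ring of
a bi-order of $P$, and hence over $\D(P)$ by (D2). We may assume
$c,c'>1$. If $\partial c'=\lambda\,\partial c$, then taking boundaries
gives $c'-1=\lambda(c-1)$, so
$$(1-c)^{-1}\partial c=(1-c')^{-1}\partial c'.$$
The left side is $\sum_{i\ge0}c^i\partial c$, the ray from $1$ to the
attracting end of $c$. The right side is the corresponding ray for
$c'$. Non-commuting elements have different attracting ends, which
proves the claim.

In general, embed $P$ in an iterated extension $E$ and choose $\pi$ as
in (a) with $\pi([c,c'])\ne1$. We obtain a cocycle $P\arr\D(E)$ with
values $0$ and $1$ at $c$ and $c'$. This solves a linear system with
coefficients in $\CC[P]$, so there is also a solution in $\D(P)$.
\end{proof}

Call a splitting as a finite graph of groups {\it tight} if it has the
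following properties. Every edge joins a black vertex to a white one.
The black groups are limit groups, the white groups are free abelian of
finite rank, and the edge groups are non-trivial. Finally, in the
Bass--Serre tree the stabilizers of two distinct edges at a black
vertex do not commute with each other.

\begin{lemma}\label{drop}
Let $M$ be a group with a tight splitting, or a free product of two
limit groups. Let $\varphi:M\arr N$ be a non-injective epimorphism onto
a locally indicable group, which is injective on the vertex groups.
Then some cocycle $M\arr\D(N)$ does not vanish on $\ker\varphi$, and
$d(N)<d(M)$.
\end{lemma}

\begin{proof}
The kernel $K$ acts freely on the Bass--Serre tree $T$. So $K$ is free
and $M$ is locally indicable. Both $z(M)$ and $d(M)$ are computed from
the vertex groups by the same formula, so they agree. It is therefore
enough to find the cocycle. The graph $K\backslash T$ is not a tree,
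and we choose an embedded cycle in it.

Suppose the splitting is tight. Lift the cycle to a path with vertices
$$q_0,p_1,q_1,\dots,p_m,q_m=kq_0\qquad(k\in K),$$
where the $q_i$ are white, and the $p_i$ are black and distinct modulo
$K$. Let $P$ be the stabilizer of $p_1$. Choose non-commuting elements
$c,c'$ fixing the edges $q_0p_1$ and $p_1q_1$ respectively, and let
$\delta_1:P\arr\D(\varphi P)$ be given by Lemma~\ref{sep}(b). By
Lemma~\ref{MV} it extends to a cocycle $\delta:M\arr\D(N)$ which is a
coboundary on the stabilizer of each black vertex outside the orbit of
$p_1$.

For a white vertex $q$ let $f(q)$ be the fixed point of its stabilizer.
This is also the fixed point of each adjacent edge group. We have
$f(gq)=\varphi(g)f(q)+\delta(g)$, and hence
$$\delta(k)=\sum_{i=1}^m\bigl(f(q_i)-f(q_{i-1})\bigr).$$
If $p_i$ is outside the orbit of $p_1$, its stabilizer has a fixed
point and the $i$th term vanishes. On the neighbours of $p_1$ the
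function $f$ takes values in $\D(\varphi P)$, by the formula for fixed
points. So if $p_i=g_ip_1$, the $i$th term lies in
$\varphi(g_i)\D(\varphi P)$. The cosets $\varphi(g_i)\varphi(P)$ are
distinct, and the first term is non-zero because
$f(q_0)=0\ne f(q_1)$. Thus $\delta(k)\ne0$ by (D1).

If $M=A*B$, put $\delta=0$ on $A$ and $\delta(g)=\varphi(g)-1$ on $B$.
Define $f(gA)=\delta(g)$ and $f(gB)=\delta(g)-\varphi(g)$ on the
vertices of $T$. Summing differences along a lift of the cycle
expresses some $\delta(k)$, $k\in K$, as a non-empty sum of distinct
elements of $N$ with signs. Again $\delta(k)\ne0$.
\end{proof}

Tight splittings arise as follows. Let $G$ be a limit group of the form
$$G=A*_{\langle c\rangle}B\qquad\mbox{or}\qquad
G=\langle A,t\mid tct^{-1}=c'\rangle,$$
with $A$ and $B$ finitely generated. Let $G\arr L$ be an epimorphism
onto a limit group in which $c\ne1$. We keep the names of elements in
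$L$, write $\bar A,\bar B$ for the images of $A,B$, and let $U$ be the
centralizer of $c$ in $\bar A$. We define an abelian subgroup $Z\le L$
and a group $M$, the {\it envelope} of $L$, in three cases.

\begin{enumerate}
\item[(i)] $G$ is an amalgam. Let $V$ be the centralizer of $c$ in
$\bar B$. Put $Z=UV$ and $M=\bar A*_UZ*_V\bar B$.
\item[(ii)] $G$ is an HNN extension and no $\bar A$-conjugate of $c'$
commutes with $c$. Let $V$ be the centralizer of $c$ in
$t^{-1}\bar At$ and put $Z=UV$. Let $M$ be the HNN extension of
$\bar A*_UZ$ whose stable letter conjugates $V\le Z$ to
$tVt^{-1}\le\bar A$ as $t$ does in $L$.
\item[(iii)] $G$ is an HNN extension and $g^{-1}c'g$ commutes with $c$
for some $g\in\bar A$. By malnormality, $\tau=g^{-1}t$ commutes with
$c$ and the coset $gU$ is unique. Put $Z=\langle U,\tau\rangle$ and
$M=\bar A*_UZ$.
\end{enumerate}

In each case $G\arr L$ factors into epimorphisms $G\arr M\arr L$, where
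$t\mapsto g\tau$ in (iii). The second map is injective on the vertex
groups. The splitting of $M$ is tight, with $Z$ as its only white
group, because the edge groups are malnormal maximal abelian subgroups
of the black groups and are not conjugate in $\bar A$ in case (ii). By
Lemma~\ref{MV}, $d(M)=d(\bar A)+d(\bar B)-1$ in case (i), and
$d(M)=d(\bar A)$ otherwise. If $G\arr L$ is the identity, then $M=G$.
If a further epimorphism $L\arr L'$ of limit groups is injective on the
black groups, then the same case occurs for $L'$, and $U$, $V$ and $Z$
map onto their counterparts.

A {\it hierarchy} of a non-trivial limit group $L$ is a finite rooted
tree of non-trivial finitely generated subgroups, with root $L$ and
abelian leaves. Each other node $G$ is non-abelian and is of one of the
forms
\begin{equation}\label{forms}
A*B,\qquad A*_{\langle c\rangle}B\ \ (A,B\mbox{ non-cyclic}),\qquad
\langle A,t\mid tct^{-1}=c'\rangle,
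\end{equation}
where $c\ne1$, and its children are the vertex groups. In these three
cases
\begin{equation}\label{betti}
b(G)=b(A)+b(B),\quad b(G)\ge b(A)+b(B)-1,\quad b(G)\ge b(A).
\end{equation}

To construct hierarchies, give abelian groups {\it height} $0$. Say
that a limit group $H$ has height at most $h$ if it splits as a finite
graph of limit groups of height less than $h$, with cyclic (possibly
trivial) edge groups closed under taking roots. A finitely generated
subgroup of $E_h$, $h\ge1$, inherits from the last amalgam a splitting
with such edge groups. Its vertex groups are abelian or conjugate into
$E_{h-1}$. Free groups have height at most $1$, so all limit groups
have finite height.

Given such a splitting of $H$, collapse non-loop edges whose group
equals one of their vertex groups until none is left. Then both ends of
a non-loop edge have non-trivial groups, and non-cyclic groups if the
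edge group is non-trivial. Now cut the edges one at a time, starting
with those outside a maximal tree, and stopping at abelian groups. Each
cut has one of the forms \eqref{forms}, where an HNN extension over the
trivial group is read as $A*\Z$. At most $b(H)$ cuts have the third
form. Repeating this with the vertex groups produces a hierarchy.

\begin{lemma}\label{local}
Every limit group $L$ has a finite subset $S\subseteq L\setminus\{1\}$
with the following property. If a non-injective epimorphism
$\varphi:L\arr L'$ of limit groups kills no element of $S$, then
$d(L')+b(L')<d(L)+b(L)$.
\end{lemma}

\begin{proof}
Let $L\ne1$ and fix a hierarchy. Each node of the second or third form
is its own envelope, and so has a tight splitting with a white group
$Z$. Put into $S$ the elements $c$ of all these nodes and a non-trivial
element of each leaf. For each leaf and each of the groups $Z$, add a
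generator of the kernel of its map to $H_1(L;\Q)$, if this kernel is
non-trivial. This is possible by (L3).

Take coefficients in $\D(L')$. By Lemma~\ref{MV} and induction from the
leaves, $z(G)=d(G)$ for every node $G$. Moreover, cocycles on $G$
extend to $L$. In particular $d(L')\le z(L)=d(L)$, so we may assume
$b(L')=b(L)$. Then $\ker\varphi$ is trivial in $H_1(L;\Q)$, and hence
$\varphi$ is injective on the leaves and on the groups $Z$. Choose a
node $G$ such that $\varphi$ is injective on its children but not on
$G$. Lemma~\ref{drop} gives a cocycle on $G$ which does not vanish on
$G\cap\ker\varphi$. Its extension to $L$ does not come from $L'$, so
$d(L')<z(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CB}]
A non-abelian limit group has $d+b\ge4$. By Lemma~\ref{local}, all
proper quotients of $L$ in some neighbourhood of $L$ are non-abelian
and have a smaller value of $d+b$. Induction gives
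$\cb(L)\le d(L)+b(L)-4$. This is the first assertion, and it yields
$\cb(F_n)\le2n-4$.

For $n\ge3$ let $w_i=x_1x_2^i$, where $x_1,x_2$ belong to a basis of
$F_{n-1}$. By the normal form theorem for amalgams,
$F_n=F_{n-1}*\langle t\rangle$ is the limit of its proper quotients
$F_{n-1}*_{\langle w_i\rangle}(\langle w_i\rangle\times\langle
t\rangle)$. By (L2), each of these is a limit of proper quotients
isomorphic to $F_{n-1}$. Thus $\cb(F_n)\ge\cb(F_{n-1})+2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{exact}]
Let $L_0\arr\dots\arr L_k$ be such a chain, and let $P_i$ be the base
of $L_i$. Fix retractions $\pi_i:L_i\arr P_i$ as in
Lemma~\ref{sep}(a). Then
$$H_1(L_i;\Q)/H_1(F;\Q)=X_i\oplus T_i,$$
where $X_i$ is spanned by the image of $P_i$ and $T_i$ is the kernel of
the map induced by $\pi_i$. Fix $0\le a\le e\le n$ and consider only
the indices with $\dim X_i=a$ and $\dim T_i=e-a$. The maps of the chain
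identify the corresponding homology groups, so these $X_i$ and $T_i$
lie in one space of dimension $e$.

We claim that $X_i\cap T_j\ne0$ for two such indices $i<j$. Suppose
not, and let $\varphi:L_i\arr L_j$ be the map of the chain. Then
$\pi_j\varphi:P_i\arr P_j$ is an isomorphism on rational homology. Its
Fox Jacobian is invertible after augmentation, and hence over $\D(P_j)$
by (D2). By Lemma~\ref{sep}(a), cocycles $L_j\arr\D(L_j)$ take
arbitrary values on the image of a basis of $P_i$. So every finitely
generated subgroup of $L_j$ containing $\varphi(P_i)$ has $d\ge r+a$.
Also the Fox gradients of the elements of $K=P_i\cap\ker\varphi$ vanish
over $\Z[P_i/K]$. This means $K=[K,K]$, and so $K=1$.

Let $P_i=E_0\le\dots\le E_h=L_i$ be the stages of $L_i$, and suppose
$\varphi$ is injective on $E_l$. Since $\varphi$ is an isomorphism on
$H_1(\,\cdot\,;\Q)$, it is injective on $C_l\times\Z^{m_l}$ by (L3).
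The defining splitting of $E_{l+1}$ is tight, and
$d(E_{l+1})=r+a\le d(\varphi E_{l+1})$. So $\varphi$ is injective on
$E_{l+1}$ by Lemma~\ref{drop}. By induction $\varphi$ is injective, a
contradiction which proves the claim.

We finish with the exterior algebra argument of Lov\'asz \cite{Lo}. Let
$\xi_i$ and $\eta_i$ be the exterior products of bases of $X_i$ and
$T_i$. Then $\xi_i\wedge\eta_i\ne0$, while $\xi_i\wedge\eta_j=0$ for
$i<j$. So the $\xi_i$ are linearly independent, and there are at most
$\binom ea$ of them. Summing over $a$ and $e$ gives
$k+1\le2^{n+1}-1$.
\end{proof}

For arbitrary chains we need hierarchies of polynomial size. Bounds of
this kind are due to Sela \cite{S} and Louder \cite{L2}.
Lemma~\ref{local} gives a short proof of the version we use.

\begin{lemma}\label{size}
Let $n\ge2$. A non-trivial limit group $L$ with $b(L)\le n$ has a
hierarchy with at most $4n^3$ nodes.
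\end{lemma}

\begin{proof}
We first show, by induction on $d(L)+b(L)$, that every finitely
generated $H\le L$ has height at most $d(L)+b(L)$. This is clear if $L$
is free. Otherwise embed $L$ in an iterated extension $E_h$ with $h$
minimal. Choose a retraction $\pi:E_h\arr E_{h-1}$ which kills no
element of the set $S$ of Lemma~\ref{local}. By minimality $\pi$ is not
injective on $L$, so $\pi(L)$ has a smaller value of $d+b$. The
non-abelian vertex groups of the splitting of $H$ induced by $E_h$ are
conjugate into $E_{h-1}$, so they embed in $\pi(L)$. The induction
hypothesis applies to them.

Thus $L$ has height at most $2n$. Consider the resulting hierarchy. By
\eqref{betti}, every node $G$ has $b(G)\le n$, and by induction there
are at most $\max\{1,2b(G)-2\}$ leaves below $G$. So there are at most
$2n-2$ leaves and fewer nodes with two children. A path from the root
to a leaf contains at most $2n\cdot n$ nodes with one child. The total
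is at most $(2n-2)2n^2+4n\le4n^3$.
\end{proof}

Now fix $n\ge2$ and put
$$s=4n^3,\qquad R_e=(n+1)^2(9s)^e\quad(0\le e\le n),\qquad
x=\frac1{sR_n}.$$
For a chain $\cL=(L_1\arr\dots\arr L_k)$ let $\alpha(\cL)$ be the
maximum of $d(N)$ over all factorizations of $L_1\arr L_k$ into
epimorphisms $L_1\arr N\arr L_k$ with $N$ locally indicable. It is
important that $N$ need not be a limit group. The {\it weight} of $\cL$
is
$$W(\cL)=\sum_{j=1}^kx^{\alpha(\cL)-d(L_j)}.$$
Each summand is at most $1$.

\begin{proposition}\label{weight}
If $b(L_1)\le e\le n$, then $W(\cL)\le R_e$.
\end{proposition}

\begin{proof}
If $L_1$ is abelian, then $W(\cL)\le k\le n+1$. This covers $e\le1$. We
use induction on $e$, and for fixed $e\ge2$ induction on $k$. By a
third induction, on $m$, we prove that
\begin{equation}\label{claim}
W(\cL)\le3m(1+1/s)^mR_{e-1}
\end{equation}
for every chain with at most $k$ terms whose first term $G$ has
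$b(G)\le e$ and has a hierarchy with $m$ nodes. This suffices, since we
can take $m\le s$ by Lemma~\ref{size}, and $(1+1/s)^s<3$.

The abelian case is done, so let $G=L_1$ be split as in \eqref{forms}.
Write $\alpha=\alpha(\cL)$, and let $A_j,B_j$ be the images of $A,B$ in
$L_j$. Call $j$ {\it early} if $c\ne1$ in $L_j$, and {\it late}
otherwise. If $G=A*B$, all indices are late. For early $j$ let $M_j$ be
the envelope of $L_j$, with its subgroups $U_j,V_j,Z_j$; in the HNN
case all references to $B$ are omitted for these $j$. For late $j$ put
$M_j=A_j*B_j$, where $B=\langle t\rangle$ in the HNN case. We always
have epimorphisms $G\arr M_j\arr L_j$, the second with free kernel.
Hence $d(M_j)\le\alpha$. Also $M_1=L_1$.

Cut the chain between the early and the late indices, and also between
$j-1$ and $j$ whenever $L_{j-1}\arr L_j$ is not injective on some
vertex group of $M_{j-1}$. Call the pieces {\it blocks}, and let $J$ be
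the set of their first indices.

\smallskip
{\it Step 1: one block.} Let $I$ be the block starting at $j$. The maps
$M_j\arr L_i$ for $i\in I$ are injective on the vertex groups. Delete
$L_j$ from the block if $M_j\arr L_j$ is an isomorphism, and call the
remaining chain $\cL'$. Suppose it is not empty. It does not contain
$L_1$, so $W(\cL')\le R_n$ by the induction on $k$. Every group $N$ in
the definition of $\alpha(\cL')$ is a proper quotient of $M_j$ in which
the vertex groups embed. So $\alpha(\cL')\le d(M_j)-1$ by
Lemma~\ref{drop}. In any case we get
$$\sum_{i\in I}x^{d(M_j)-d(L_i)}\le1+xR_n=1+1/s.$$
Therefore
\begin{equation}\label{blocks}
W(\cL)\le(1+1/s)\sum_{j\in J}x^{\alpha-d(M_j)}.
\end{equation}

\smallskip
{\it Step 2: late blocks.} Delete repetitions from the sequences of the
$A_j$ and of the $B_j$, for late $j$, to obtain chains $\cA'$ and
$\cB'$. Their terms have $b\le e-1$. For the first two forms in
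\eqref{forms} this follows from \eqref{betti}. For the third, $G$ maps
onto $A_j*\Z$ and $B_j$ is cyclic.

If $N$ attains $\alpha(\cA')$ and $j$ is late, then $N*B_j$ occurs in
the definition of $\alpha$. Hence
$$\alpha-d(M_j)\ge\alpha(\cA')-d(A_j),$$
and the same holds with $B$ in place of $A$. Every late block starts at
a new term of $\cA'$ or of $\cB'$. So the late indices contribute at
most $W(\cA')+W(\cB')\le2R_{e-1}$ to the sum in \eqref{blocks}.

\smallskip
{\it Step 3: early blocks.} Define chains $\cA$ and $\cB$ in the same
way from the early indices $1,\dots,p$. They start with $A$ and $B$,
and they have at most $k$ terms, so \eqref{claim} applies to them by
the induction on $m$.

Let $N$ attain $\alpha(\cA)$, and let $j\le p$. Form
$N'=N*_{\langle c\rangle}B_j$ or $N'=\langle N,t\mid tct^{-1}=c'\rangle$,
according to the form of $G$. There are epimorphisms
$G\arr N'\arr L_p$. The kernel of the second meets the edge groups
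trivially, so it is a free product of locally indicable groups. Hence
$N'$ is locally indicable and $d(N')\le\alpha$. By Lemma~\ref{MV},
$$\alpha-d(M_j)\ge d(N')-d(M_j)=\alpha(\cA)-d(A_j),$$
and again the same holds for $B$. So the early blocks which start at a
new term of $\cA$ or of $\cB$ contribute at most
$$W(\cA)+W(\cB)\le3(m-1)(1+1/s)^{m-1}R_{e-1}.$$

\smallskip
{\it Step 4: the remaining blocks.} These start at early indices $j>1$
at which the black groups do not change, but the epimorphism
$Z_{j-1}\arr Z_j$ is not injective. We show that there are at most
$(n+1)^2$ such indices. At most $n$ of them have $b(L_j)<b(L_{j-1})$.

Suppose such an index falls under case (iii). Then $U_{j-1}$ has
infinite index in $Z_{j-1}$ and $U_j$ has finite index in $Z_j$. So a
non-zero power of $\tau$ lies in $A_j$. At all later early indices case
(iii) holds with the same $\tau$, and the index stays finite. Thus this
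happens at most once.

In cases (i) and (ii), let $\rho_j$ be the rank of the image of
$U_j\cap V_j$ in $H_1(L_j;\Q)$. While $b(L_j)$ is constant, $\rho_j$
does not decrease. Consider one of our indices with
$b(L_j)=b(L_{j-1})$. By (L3), the image of $Z_{j-1}$ in homology has
rank at least $\rk Z_{j-1}-1\ge\rk Z_j$. So $Z_j$ embeds in
$H_1(L_j;\Q)$. The ranks of $U$ and $V$ have not changed and the rank
of $Z=UV$ has dropped, whence
$$\rho_j=\rk(U_j\cap V_j)>\rk(U_{j-1}\cap V_{j-1})\ge\rho_{j-1}.$$
This happens at most $n$ times for each of the at most $n$ values of
$b(L_j)$. Altogether there are at most $n+1+n^2\le R_{e-1}$ remaining
blocks, and each contributes at most $1$.

\smallskip
Inserting Steps 2, 3 and 4 in \eqref{blocks} we find
$$W(\cL)\le(1+1/s)\bigl(3(m-1)(1+1/s)^{m-1}+3\bigr)R_{e-1},$$
which implies \eqref{claim}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
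Let $\cL$ be a chain of length $k$ starting with $F_n$. Then
$\alpha(\cL)=n$, so each of the $k+1$ summands of $W(\cL)$ is at least
$x^n$. Proposition~\ref{weight} gives
$k+1\le R_nx^{-n}\le(sR_n)^{n+1}$. Finally
$$sR_n=4n^3(n+1)^2(36n^3)^n\le(4n)^{3(n+2)},$$
so $\kappa(n)\le(4n)^{3(n+1)(n+2)}$.
\end{proof}

\end{document}
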